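\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[left=22truemm,right=22truemm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Aff}{{\rm Aff}}
\newcommand{\el}{{\rm el}}
\newcommand{\ab}{{\rm ab}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
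\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}

\title{Prescribed $p$-Class Groups in Fixed Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We prove that there is an integer $D_p$ such that every finite abelian group of exponent $p^e$ and rank at least $40pe$ is the $p$-class group of infinitely many totally real fields of degree $D_p$. One can take $D_p=p$ for $p \leq 37$. In particular, all but finitely many abelian $3$-groups of a given exponent are $3$-class groups of cubic fields. The fields are found in a large grid of degree $p$ extensions, by controlling the relations of a tamely ramified pro-$p$ Galois group.
\end{abstract}

\maketitle

\section{Introduction}

It is an old question which finite abelian groups occur as class groups of number fields. More is known if we fix a prime $p$ and consider only the $p$-class group $A_F$ of a number field $F$. F. Gerth realized every elementary abelian $p$-group in \cite{Ge}, and O. Yahagi realized every finite abelian $p$-group in \cite{Ya}. Later, M. Ozaki proved in \cite{Oz} that every finite $p$-group is the Galois group of a $p$-class field tower. For a group of order $p^n$, F. Hajir, C. Maire, and R. Ramakrishna obtained such a field of degree at most $p^{n+2}$ in \cite{HMR}. For odd $p$ and an abelian group of exponent $p^e$, the recent work \cite{Ki} of K.-S. Kim gives the bound $O_p(p^e n^2)$.

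Beyond the elementary abelian case, the degrees in these constructions grow with the group. On the other hand, the Cohen--Lenstra heuristics predict that, for odd $p$, every finite abelian $p$-group occurs already for quadratic fields.

The strongest results in fixed degree concern cyclic fields $F$ of degree $p$. Let $\sigma$ be a generator of $\Gal(F/\bQ)$. The distribution of $(\sigma-1)A_F$ was determined by A. Smith in \cite{Sm1} and \cite{Sm2}, and by P. Koymans and C. Pagano in \cite{KP} under the generalized Riemann hypothesis. For odd $p$, however, the group $A_F$ is then a $\bZ_p[\zeta_p]$-module, which restricts its structure. For example, it is never isomorphic to $\bZ/p^3 \oplus (\bZ/p)^k$.

Suppose that $p$ is odd. We are led to two problems on number fields of one degree, which may depend on $p$ but not on the group. The first is to realize every finite abelian $p$-group as $pA_F$, that is, to prescribe the $p^k$-ranks of the class group for all $k \geq 2$. The second is to realize every finite abelian $p$-group as $A_F$ itself. As far as we know, both have been open for every odd $p$.

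\subsection*{Class groups in fixed degree}
We show that there is a power $D_p$ of $p$ with the following property: \emph{every finite abelian group of exponent $p^e$ and rank at least $40pe$, where $e \geq 1$, is isomorphic to $A_F$ for infinitely many totally real fields $F$ of degree $D_p$} (Theorem \ref{main}). This solves the first problem (Corollary \ref{ranks}), and it solves the second for all but finitely many groups of each exponent. The group need not have any summand of order $p$. For $p \leq 37$ we may take $D_p=p$ (Example \ref{small}). Thus, for instance, $(\bZ/3^e)^r$ is the $3$-class group of infinitely many cubic fields whenever $r \geq 120e$.

\begin{remark}
We do not solve the second problem completely. Groups whose rank is small compared with $e$, such as cyclic groups, are not covered. Our method needs a number of totally ramified primes which grows with $e$, and by \cite{RZ} such primes force the rank of the class group to be large.
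\end{remark}

\subsection*{Controlling relations using grids of primes}
Our fields are extensions of degree $p$ of a fixed field, whose Galois closures have the affine group of $\bF_p$ as Galois group. Their class groups can be read off from the Frobenius and inertia elements in a presentation of a pro-$p$ Galois group. We use the Chebotarev density theorem to prescribe those terms of these elements in which no prime is repeated (Proposition \ref{realize}). We have no control over the other terms. We therefore allow many choices for each ramified prime, and make the controlled terms so irregular that the other terms cannot cancel them. Some choice then gives exactly the relations that we want (Proposition \ref{select}).

\begin{remark}
The idea of varying the ramified primes in a product set, on which the top order term is governed by a Frobenius element, is due to Smith \cite{Sm1}. We keep track of these terms with the cube groups of B. Host and B. Kra (See \cite{HK} and \cite[Appendix E]{GT}). The quotient that we use is modelled on the link groups of J. Milnor \cite{Mil}. Lemma \ref{uniform} is a standard estimate, as in \cite{BNS}, and Lemma \ref{oneprime} is of a type that goes back to J. Neukirch \cite{Ne}. Units are used to remove unwanted classes, as they are in \cite{Oz} and \cite{HMR}.
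\end{remark}

\subsection*{Notation}
Throughout, $p$ is an odd prime. The rank of a finite abelian $p$-group $A$ is $\dim_{\bF_p} A/pA$. We put $[a,b]=aba^{-1}b^{-1}$, and write $N=N_1 \supseteq N_2 \supseteq \cdots$ for the lower central series of a group $N$. Subgroups of profinite groups are closed. For a pro-$p$ group $P$, let $P^{\el} := P/P^p[P,P]$. The symbol $\bE$ denotes the average over a finite set.

For a field $K$, let $G_K$ be its absolute Galois group. If $v$ is a finite prime of a number field $K$, then $\Fr_v$ and $\sigma_v$ denote a Frobenius element and a generator of inertia in the tame quotient of $G_{K_v}$. They satisfy $\Fr_v \sigma_v \Fr_v^{-1} = \sigma_v^{{\rm N}v}$.

\section{Preliminaries}

\begin{definition}
Let $X_1, \ldots, X_j$ be finite sets, $\Gamma$ a finite abelian group, and $\eta>0$. A map $\alpha \colon X_1 \times \cdots \times X_j \to \Gamma$ is $\eta$-uniform if
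\[
\left| \bE_x \, \psi(\alpha(x)) F_1(x) \cdots F_j(x) \right| \leq \eta
\]
for every non-trivial character $\psi$ of $\Gamma$ and all complex functions $F_k$ such that $|F_k| \leq 1$ and $F_k$ is independent of the $k$-th coordinate.
\end{definition}

\begin{lemma}\label{uniform}
Fix $j \geq 2$, $\Gamma$, and $\eta$. If the sets $X_k$ have $m$ elements and $m$ is large enough, then an $\eta$-uniform map exists.
\end{lemma}
\begin{proof}
By $j$ applications of the Cauchy--Schwarz inequality, the $2^j$-th power of the left hand side is at most the non-negative number
\[
U_\psi := \bE_{x^0, x^1} \prod_{\omega \in \{0,1\}^j} \psi\left( \alpha(x_1^{\omega_1}, \ldots, x_j^{\omega_j}) \right)^{(-1)^{\omega_1 + \cdots + \omega_j}}.
\]
Choose the values of $\alpha$ independently and uniformly at random. The product has mean zero unless $x^0_k=x^1_k$ for some $k$. Hence some $\alpha$ satisfies $\sum_{\psi \neq 1} U_\psi \leq j|\Gamma|/m$.
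\end{proof}

\begin{lemma}\label{antichain}
Let $c \geq 4$ and let $S$ be a finite set with $|S| \geq 20c+42$. Then there is a family $\cA$ of subsets of $S$ with the following properties.
\begin{itemize}
\item[(1)] Every member has at least three elements, and no member contains another.
\item[(2)] Let $s \in S$ and $n \in \{3\} \cup \{5, \ldots, c+1\}$. Join two elements $k, k'$ of $S \setminus \{s\}$ if $\{s,k,k'\}$ is contained in a member with $n$ elements. Then the resulting graph on $S \setminus \{s\}$ is connected.
\end{itemize}
\end{lemma}
\begin{proof}
Write $S = S_0 \sqcup \cdots \sqcup S_5$ with $|S_0| \geq 42$ and $|S_\kappa| \geq 4c$ for $\kappa \geq 1$. Choose $21$ disjoint two-element subsets $Z_{ab}=Z_{ba}$ of $S_0$, where $0 \leq a \leq b \leq 5$. For $1 \leq \kappa \leq 5$ and $5 \leq n \leq c+1$, choose a set $R_{\kappa,n} \subseteq S_\kappa$ of $n-2$ elements, three of which lie in no other $R_{\kappa,n'}$. We say that $\kappa \in \{1, \ldots, 5\}$ is allowed for $s$ if $s \notin S_\kappa \cup \bigcup_b Z_{\kappa b}$. For each $s$, at most two values are not allowed. Let $\cA$ consist of
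\begin{itemize}
\item the three-element sets $\{s,k,z\}$ with $s \in S_a$, $k \in S_b$, and $z \in Z_{ab}$,
\item the sets $R_{\kappa,n} \cup \{s,k\}$ such that $s \neq k$ and $\kappa$ is allowed for both $s$ and $k$.
\end{itemize}

A set of the second kind is not contained in another, because of the three private elements. Suppose that $\{s,k,z\}$ is of the first kind and is contained in $R_{\kappa,n} \cup \{s',k'\}$. Then $z \in \{s',k'\}$, so $s$ or $k$ lies in $S_\kappa$. Thus $\kappa$ is not allowed for $z$, which is a contradiction. This proves (1).

Let $s \in S_a$ and $n=3$. Choose $z_b \in Z_{ab} \setminus \{s\}$ for each $b$. Every element of $S_b \setminus \{s\}$ is equal or joined to $z_b$. In particular, every $z_b$ is equal or joined to $z_0$. Now let $n \geq 5$. Every $k \neq s$ is joined to all of $R_{\kappa,n}$ for some $\kappa$ which is allowed for $s$. If $\kappa \neq \kappa'$ are allowed for $s$, then the elements of $R_{\kappa',n}$ are joined to those of $R_{\kappa,n}$. This proves (2).
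\end{proof}

In the rest of this section, let $N$ be a finite $p$-group generated by elements of order $p$, so that each $N_j/N_{j+1}$ is killed by $p$. Let $E = N \rtimes \Delta$ for a finite group $\Delta$, and put $N_0 := E$. Let $\cP$ be a finite set. We fix a total order on the set $2^{\cP}$ of its subsets which refines inclusion. We also fix a family of subsets, called faces, which contains the singletons and is closed under taking subsets.

For $a \in E$ and $I \subseteq \cP$, let $a^I \colon 2^{\cP} \to E$ be the map which sends $x$ to $a$ if $I \subseteq x$, and to $1$ otherwise. Under pointwise multiplication, we have
\begin{equation}\label{comm}
[a^I, b^{I'}] = [a,b]^{I \cup I'}.
\end{equation}
Every map $u \colon 2^{\cP} \to E$ is uniquely an ordered product $\prod_I (u_I)^I$, as one sees by solving $u(x)=\prod_{I \subseteq x} u_I$ inductively. We call $u_I \in E$ the $I$-component of $u$.

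\begin{definition}\label{cube}
Put $N^+_\emptyset := 1$. Put $N^+_I := N_{|I|+1}$ if $I$ is a non-empty face, and $N^+_I := N_{|I|}$ if $I$ is not a face. Define
\[
\cC := \{ u \mid u_I \in N_{|I|} \text{ for all } I \}, \qquad \cC^+ := \{ u \mid u_I \in N^+_I \text{ for all } I \}.
\]
For $i \in \cP$, define $(\partial_i u)(x) := u(x \setminus \{i\})$.
\end{definition}

\begin{lemma}\label{cubelem}
\begin{itemize}
\item[(1)] The set $\cC$ is a group and $\cC^+$ is a normal subgroup. Two elements of $\cC$ have the same class in $\overline{\cC} := \cC/\cC^+$ if and only if their $I$-components agree modulo $N_I^+$ for all $I$.
\item[(2)] The map $\partial_i$ induces an endomorphism of $\overline{\cC}$, whose kernel $M_i$ is an elementary abelian $p$-group.
\item[(3)] If $a \in N_{|I|}$ and $I \cup \{i\}$ is not a face, then $a^I$ centralizes $M_i$.
\end{itemize}
\end{lemma}
\begin{proof}
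Let $I_1 < I_2 < \cdots$ be the subsets of $\cP$. Let $\cC_k$ be the group generated by the $a^{I_l}$ with $l \geq k$ and $a \in N_{|I_l|}$. By \eqref{comm}, it is normal in $\cC_1$. Hence $\cC_k = (N_{|I_k|})^{I_k} \cC_{k+1}$, and so $\cC_1=\cC$. We have $[N_{|I|}, N^+_{I'}] \subseteq N^+_{I \cup I'}$ for all $I$ and $I'$. Thus the same argument shows that $\cC^+$ is a group, and it is normal in $\cC$. The ordered product therefore gives a surjection $\prod_I N_{|I|}/N_I^+ \to \overline{\cC}$ between sets of the same cardinality. This proves (1).

The homomorphism $\partial_i$ deletes the factors $(u_I)^I$ with $i \in I$. Hence it preserves $\cC$ and $\cC^+$, and $M_i$ is generated by the $a^I$ with $i \in I$ and $a \in N_{|I|}$. These elements are killed by $p$ in $\overline{\cC}$. They commute by \eqref{comm}, since $|I|+|I'| > |I \cup I'|$ when $i \in I \cap I'$. The assertion (3) also follows from \eqref{comm}.
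\end{proof}

\section{Subgroups of Wreath Products}\label{wreath}

From now on, we fix a group $A = \bigoplus_{s=1}^r \bZ/p^{e_s}$ with $1 \leq e_s \leq e$ and $r \geq 40pe$. Put
\[
C := (\bZ/p^{e+1})^r, \qquad c := (p-1)(e+1), \qquad S := \{1, \ldots, r+2\}.
\]
Then $c \geq 4$ and $|S| \geq 20c+42$. We fix a family $\cA$ as in Lemma \ref{antichain}, and call a subset of $S$ a face if it contains no member of $\cA$. Every proper subset of a member of $\cA$ is a face. We also fix elements $d_s \in C$ for $s \in S$ such that
\begin{equation}\label{presA}
C/\langle p d_s \mid s \in S \rangle \simeq A.
\end{equation}

\begin{lemma}\label{affine}
There are elements $\lambda_s \in \bF_p^\times$ and $a_s \in C$ for $s \in S$ such that
\begin{itemize}
\item[(1)] $a_1=0$, $\sum_s \lambda_s = 0$, and $\sum_s \lambda_s a_s = 0$ in $C/pC$,
\item[(2)] for each $s$, the elements $a_k - a_{k'}$ with $k, k' \neq s$ generate $C$.
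\end{itemize}
\end{lemma}
\begin{proof}
Let $U \subseteq \bF_p^S$ be the space of vectors with sum zero. Since $p$ is odd, it contains a vector $\lambda$ with no zero coordinate. Identify $U/\bF_p\lambda$ with $C/pC$, and let $a_s$ be a lift of the difference of the $s$-th and the first standard basis vectors, with $a_1=0$. Then (1) is clear. The differences in (2) span $\{u \in U \mid u_s=0\}$, which is a complement of $\bF_p\lambda$.
\end{proof}

Let $V := \bF_p$, $H := \bF_p^\times$, and let $\Aff := V \rtimes H$ act on $V$ by affine maps. We write $\tau$ for the translation by $1$. For an abelian group $X$, let $X^V$ be the group of maps $V \to X$ and $X \wr \Aff := X^V \rtimes \Aff$.

Let $Y$ be a finite $\bF_p[H]$-module with $Y^H=0$. For $a \in C$, let $\delta_a \in C^V$ have the value $a$ at $0$ and vanish elsewhere. For $y \in Y$, define $b_y \in Y^V$ by $b_y(0)=0$ and $b_y(u) = u^{-1} \cdot y$ for $u \in H$, where the dot denotes the action of $H$ on $Y$. The map $y \mapsto b_y$ embeds $\Delta := Y \rtimes H$ in $(C \oplus Y) \wr \Aff$. In the latter group, we put
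\[
g_s := \delta_{a_s} \tau \delta_{a_s}^{-1} \qquad (s \in S).
\]
Then $g_1=\tau$, each $g_s$ has order $p$, and $h g_s h^{-1}$ is the $h$-th power of $g_s$ for $h \in H$.

\begin{definition}
Let $N$ be the group generated by the $Y$-conjugates of the $g_s$, and $E := N \rtimes \Delta$. Let $W$ be the image of $N$ in $C \wr \Aff$. For a non-empty set $J \subseteq S$ with $j$ elements, let $\Gamma_J \subseteq N_j/N_{j+1}$ be the subspace spanned by the commutators $[g'_1,[g'_2, \ldots, g'_j] \cdots ]$, where $g'_1, \ldots, g'_j$ are $Y$-conjugates of the elements $g_s$ with $s \in J$, each $s$ being used once.
\end{definition}

There is a natural homomorphism $E \to (C \oplus Y) \wr \Aff$. The spaces $\Gamma_J$ are stable under $H$. For $d \in C$, let $\omega_d \in C^V$ have the value $(1-p)d$ at $0$ and the value $d$ elsewhere.

\begin{lemma}\label{span}
\begin{itemize}
\item[(1)] For $j \geq 2$, the spaces $\Gamma_J$, where $J$ runs through the faces with $j$ elements, span $N_j/N_{j+1}$.
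\item[(2)] We have $W^H = \{\omega_d \mid d \in C\}$.
\item[(3)] Suppose that $W_j^H \neq W_{j+1}^H$. Then $j \geq 2$. For every $s \in S$, the images of the spaces $\Gamma_{J \setminus \{s\}}^H$, where $s \in J \in \cA$ and $|J|=j+1$, span $W_j^H/W_{j+1}^H$.
\end{itemize}
\end{lemma}
\begin{proof}
We have $y g_s y^{-1} = \big( (1-\tau)(\delta_{a_s}+b_y) \big) \tau$. Hence $N = B \rtimes V$, where $B$ is the $\bZ[V]$-module generated by the $(\tau-1)\delta_a$ and the $(\tau-1)b_y$. Thus $N_j = (\tau-1)^{j-1}B$ for $j \geq 2$. Since $B$ is a $\bZ[\zeta_p]$-module killed by $p^{e+1}$, we have $N_{c+1}=1$.

For $b, b' \in B$, we compute $[b\tau, b'\tau] = (1-\tau)(b-b')$ and $[b\tau, b'] = (\tau-1)b'$. Therefore, if $|J| = j \geq 2$, then $\Gamma_J$ is spanned by the elements
\begin{equation}\label{gamma}
(\tau-1)^j \delta_{a_k - a_{k'}} \quad (k,k' \in J), \qquad (\tau-1)^j b_y \quad (y \in Y).
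\end{equation}
By Lemma \ref{antichain} (2), any two elements of $S$ lie in a member of $\cA$ with $c+1$ elements. Hence they lie in a face with $j$ elements whenever $2 \leq j \leq c$. This proves (1).

The group $W$ is the semidirect product of $V$ with the group of maps $V \to C$ whose values have sum zero. This gives (2).

An element $h \in H$ acts on $W_j/W_{j+1}$ by the scalar $h^j$, and $W_j^H/W_{j+1}^H = (W_j/W_{j+1})^H$. Under the assumption of (3), we thus have $(p-1) \mid j$ and $j \leq c$. In particular, $j+1 \in \{3\} \cup \{5, \ldots, c+1\}$, and $\Gamma_{J \setminus \{s\}}^H$ has the same image in $W_j/W_{j+1}$ as $\Gamma_{J \setminus \{s\}}$. Now (3) follows from \eqref{gamma}, Lemma \ref{antichain} (2), and Lemma \ref{affine} (2).
\end{proof}

\section{Tamely Ramified Galois Groups}

In this section, we recall two results from Galois cohomology and use them to choose primes. We work with an extension $K'/K$ which satisfies the following conditions.

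\begin{hypothesis}\label{hyp}
\begin{itemize}
\item[(H.1)] $K'/K$ is a cyclic extension of degree $p-1$ of totally real number fields, and $[K'(\mu_p):K']=p-1$.
\item[(H.2)] The class number of $K$ is prime to $p$.
\item[(H.3)] The rank $\rho$ of $A_{K'}$ is less than $[K:\bQ]$.
\end{itemize}
\end{hypothesis}

We identify $\Gal(K'/K)$ with $H=\bF_p^\times$ and fix a generator $h$. Let $L_0$ be the maximal unramified elementary abelian $p$-extension of $K'$, and put $Y := \Gal(L_0/K')$. Then $\dim Y=\rho$, and $Y^H=0$ by (H.2). We identify $\Gal(L_0/K)$ with $\Delta = Y \rtimes H$, and use the groups $N$, $E$, and $W$ attached to this $Y$ in Section \ref{wreath}.

Let $T$ be a finite set of primes of $K$ such that the residue field $\bF_\fl$ of each prime $\fl$ of $K'$ above $T$ has order congruent to $1$ modulo $p$. Let $K'_T$ be the maximal pro-$p$ extension of $K'$ unramified outside $T$. Put $P_T := \Gal(K'_T/K')$ and $\cG_T := \Gal(K'_T/K)$. Let $\cU_T \subseteq K'^\times/p$ be the group of classes which have valuation divisible by $p$ at every finite prime, and are $p$-th powers at the primes above $T$.

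\begin{theorem}[Shafarevich, Koch]\label{koch}
\begin{itemize}
\item[(1)] There is an exact sequence of $\bF_p[H]$-modules
\[
0 \to \cU_T \to \cU_\emptyset \to \bigoplus_{\fl \mid T} \bF_\fl^\times/p \to P_T^{\el} \to Y \to 0.
\]
\item[(2)] If $\cU_T=0$, then the map $H^2(P_T, \bF_p) \to \bigoplus_{\fl \mid T} H^2(K'_\fl, \bF_p)$ is injective.
\end{itemize}
\end{theorem}
\begin{proof}
See \cite[Chapter 11, especially Theorem 11.3]{Ko} or \cite[Section 10.7]{NSW}.
\end{proof}

\begin{lemma}\label{sigma}
There are a class $\varepsilon \in \cU_\emptyset$, a finite set $\Sigma$ of primes of $K$ which split completely in $L_0(\mu_{|N|})$, and distinct primes $v_0, \ldots, v_\rho \in \Sigma$ such that
\begin{itemize}
\item[(1)] $\cU_\Sigma=0$,
\item[(2)] $h$ acts on $\varepsilon$ by the scalar $h \in \bF_p^\times$, and $\varepsilon$ is not a $p$-th power at the primes above $v_0$,
\item[(3)] the map $\cU_\emptyset \to \bigoplus_{\fl \mid v_1 \cdots v_\rho} \bF_\fl^\times/p$ is surjective and kills $\varepsilon$.
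\end{itemize}
\end{lemma}
\begin{proof}
Since $p \nmid |H|$, the unit theorem gives $(\mathcal{O}_{K'}^\times/p) \oplus \bF_p \simeq \bF_p[H]^{[K:\bQ]}$. By (H.3), we can write $\cU_\emptyset = \bF_p[H]^\rho \oplus \langle \varepsilon \rangle \oplus \cU'$ as $\bF_p[H]$-modules, where $h$ acts on $\varepsilon \neq 1$ as required.

Complex conjugation is central in $\Gal(L_0(\mu_{|N|})/K')$ and acts by $-1$ on $\mu_p$. Hence the first cohomology of this group with values in $\mu_p$ vanishes, and $\cU_\emptyset$ injects into $L_0(\mu_{|N|})^\times/p$. By Kummer theory and the Chebotarev density theorem, every linear form on $\cU_\emptyset$ is, up to a non-zero scalar, the map $\cU_\emptyset \to \bF_\fl^\times/p$ for infinitely many primes $\fl$ which lie above primes of $K$ splitting completely in $L_0(\mu_{|N|})$.

For $1 \leq l \leq \rho$, choose $v_l$ by using the coefficient of the identity in the $l$-th copy of $\bF_p[H]$. Choose $v_0$ by using a form which is non-zero on $\varepsilon$. Finally, add primes whose forms span the dual of $\cU_\emptyset$.
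\end{proof}

For a finite $\bF_p[G_K]$-module $M$, put $M^* := \Hom(M, \mu_p)$. A class is called unramified at $v$ if its restriction to the inertia group is trivial. Let $H^1_{\rm ur}(K_v,M)$ be the group of such local classes.

\begin{theorem}[Poitou--Tate]\label{pt}
Let $T$ be a finite set of finite primes of $K$. Let $\cY \subseteq H^1(K,M^*)$ be the finite group of classes which are orthogonal to $H^1_{\rm ur}(K_v,M)$ for all $v \notin T$. For a prime $\fq \notin T$, an element of
\[
\bigoplus_{v \in T} H^1(K_v,M) \oplus H^1(K_\fq,M)/H^1_{\rm ur}(K_\fq,M)
\]
comes from a class in $H^1(K,M)$ unramified outside $T \cup \{\fq\}$ if and only if it is orthogonal to $\cY$ under the sum of the local Tate pairings.
\end{theorem}
\begin{proof}
This is a standard consequence of the Poitou--Tate sequence \cite[(8.6.10)]{NSW}. Compare \cite[Theorem 2.3.4]{MR}.
\end{proof}

\begin{lemma}\label{oneprime}
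Let $L$ be a finite $p$-extension of $K'$ which is Galois over $K$. Let $M$ be an $\bF_p[\Gal(L/K)]$-module generated by an element $g$, and suppose that $\gamma \in \Gal(L/K)$ multiplies $g$ by the scalar $h$. Let $T$ be a finite set of finite primes of $K$, and let $z_v \in H^1(K_v,M)$ for $v \in T$. Then there are infinitely many primes $\fq$ of $K$, unramified in $L$, such that
\begin{itemize}
\item[(1)] $\Fr_\fq$ maps to $\gamma$ for a suitable place above $\fq$, and ${\rm N}\fq \equiv h \bmod p$,
\item[(2)] some $z \in H^1(K,M)$ is unramified outside $T \cup \{\fq\}$, restricts to $z_v$ for all $v \in T$, and satisfies $z(\sigma_\fq)=g$ for a suitable choice of $\sigma_\fq$.
\end{itemize}
\end{lemma}
\begin{proof}
Fix a generator $\zeta$ of $\mu_p$, and use it to identify $\mu_p$ with $\bF_p$ as a group. We claim that the homomorphism
\[
G_{L(\mu_p)} \to \Hom(\cY, \bF_p), \quad \sigma \mapsto \big( y \mapsto y(\sigma)(g) \big)
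\]
is surjective. Suppose that $y \in \cY$ is killed by its image. Then $y(G_{L(\mu_p)})$ is a $G_K$-submodule of $M^*$ which kills $g$, so it is zero. Thus $y$ comes from $H^1(L(\mu_p)/K, M^*)$. This group vanishes, because $\Gal(L(\mu_p)/L)$ has order $p-1$ and acts on $M^*$ by a non-trivial character. This proves the claim.

By (H.1), some $\sigma_0 \in G_K$ restricts to $\gamma$ and sends $\zeta$ to $\zeta^h$. Multiplying $\sigma_0$ on the left by an element of $G_{L(\mu_p)}$, we obtain an element $\sigma$ with the same properties for which $y \mapsto y(\sigma)(g)$ is any given linear form on $\cY$. Let $\fq$ be a prime whose Frobenius element agrees with $\sigma$ on a sufficiently large finite extension. The map $\mu_p \to M$ sending $\zeta$ to $g$ is $G_{K_\fq}$-equivariant. The image of the Kummer class of a uniformizer takes the value $g$ on a suitable $\sigma_\fq$, and its pairing with $y \in \cY$ is $y(\sigma)(g)$, up to a universal sign. Choose $\sigma$ so that this pairing equals $-\sum_{v \in T} \langle z_v, y \rangle_v$, and apply Theorem \ref{pt}.
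\end{proof}

\section{Controlling Relations using Grids of Primes}

We keep Hypothesis \ref{hyp} and fix $\varepsilon$ and $\Sigma$ as in Lemma \ref{sigma}. Let $\eta>0$ be a number which will be chosen in terms of $N$, $W$, $S$, and $\Sigma$ alone.

\subsection{Galois Realization of Cube Groups}

Let $X_s$ $(s \in S)$ be disjoint sets with $m$ elements, where $m$ is large in terms of $\eta$. Put $\cP := \bigsqcup_s X_s$, and write $s(i)$ for the index with $i \in X_{s(i)}$. For $J \subseteq S$, we regard the elements of $X_J := \prod_{s \in J} X_s$ as subsets of $\cP$. We write $x_J \in X_J$ for the projection of $x \in X_S$.

We call $I \subseteq \cP$ a face if $s(I)$ is a face. We order the subsets of $\cP$ first by cardinality, then by a fixed order on the sets $s(I)$, and then arbitrarily. In particular, the order of the subsets $x_J$ of $x \in X_S$ does not depend on $x$. Let $\overline{\cC}$ be the group attached to $E$ and these data in Lemma \ref{cubelem}. We embed $\Delta$ in it by the constant maps, and define
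\[
\hat{g}_i := (g_{s(i)})^{\{i\}}, \qquad Q := \langle \Delta, \ \hat{g}_i \mid i \in \cP \rangle \subseteq \overline{\cC}.
\]
By \eqref{comm}, if $I \in X_J$ and $\gamma \in \Gamma_J$, then $\gamma^I$ is a well-defined element of $Q$.

Fix a basis $y_1, \ldots, y_\rho$ of $Y$. For $v \in \Sigma$, define $n_v \in N$ by $n_{v_l} := [y_l, g_1] = (1-\tau)b_{y_l}$ for $1 \leq l \leq \rho$, and $n_v := 1$ otherwise. Define $\alpha_{v,s} \in \Gamma_{\{s\}}$ by
\[
\alpha_{v_0,s} := \lambda_s g_s, \qquad \alpha_{v_l,1} := n_{v_l} \quad (1 \leq l \leq \rho), \qquad \alpha_{v,s} := 0 \quad \text{otherwise}.
\]
By Lemma \ref{affine} (1), we have
\begin{equation}\label{linear}
\sum_{s \in S} \alpha_{v,s} = n_v \quad \text{in } N/N_2 \qquad (v \in \Sigma).
\end{equation}
Using Lemma \ref{uniform}, we choose $\eta$-uniform maps
\[
\alpha_J \colon X_J \to \prod_{v \in \Sigma} \Gamma_J \quad (J \text{ a face}, \ |J| \geq 2), \qquad
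\beta_J \colon X_J \to \prod_{s \in J} \Gamma_{J \setminus \{s\}}^H \quad (J \in \cA).
\]

\begin{definition}\label{model}
We define elements $\hat{w}_v$ $(v \in \Sigma)$ and $\hat{f}_i$ $(i \in \cP)$ of $Q$ by their components. All the components which are not listed are trivial.
\begin{itemize}
\item The $\{i\}$-component of $\hat{w}_v$ is $\alpha_{v,s(i)}$. If $J$ is a face with $|J| \geq 2$ and $I \in X_J$, then its $I$-component is $\alpha_J(I)_v$.
\item If $s(i) \in J \in \cA$ and $I \in X_{J \setminus \{s(i)\}}$, then the $I$-component of $\hat{f}_i$ is $\beta_J(I \cup \{i\})_{s(i)}$.
\end{itemize}
\end{definition}

The element $\hat{f}_i$ commutes with $H$ and is fixed by $\partial_i$. It centralizes $M_i$ by Lemma \ref{cubelem} (3). These properties are preserved if we apply any of the maps $\partial_k$ to $\hat{f}_i$. Let $\tilde{f}_i$ be the $(p-1)$-th root of $\hat{f}_i$ in the $p$-group $\langle \hat{f}_i \rangle$.

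\begin{proposition}\label{realize}
There are distinct primes $\fq_i$ $(i \in \cP)$ of $K$, outside $\Sigma$ and any given finite set, with ${\rm N}\fq_i \equiv h \bmod p$, and a surjection $\varphi \colon \cG_T \to Q$ lifting $\cG_T \to \Delta$, where $T := \Sigma \cup \{\fq_i \mid i \in \cP\}$, such that for suitable choices of the elements $\sigma_v$ and $\Fr_v$ and of places above $T$,
\begin{itemize}
\item[(1)] $\varphi(\sigma_v) = \hat{w}_v$ and $\varphi(\Fr_v)=1$ for $v \in \Sigma$,
\item[(2)] $\varphi(\sigma_{\fq_i}) = \hat{g}_i$ and $\varphi(\Fr_{\fq_i}) = h m_i \tilde{f}_i$ with $m_i \in M_i^H$ for $i \in \cP$.
\end{itemize}
\end{proposition}
\begin{proof}
Number the elements of $\cP$. Let $Q_k := \langle \Delta, \hat{g}_1, \ldots, \hat{g}_k \rangle$, and let $\partial_{>k} \colon Q \to Q_k$ be the composite of the $\partial_i$ with $i>k$. We construct inductively primes $\fq_k$, elements $m_k \in M_k^H \cap Q_k$, and surjections $\varphi_k \colon G_K \to Q_k$. We require that $\varphi_k|_{G_{K'}}$ is unramified outside $\Sigma \cup \{\fq_1, \ldots, \fq_k\}$, and that the restrictions of $\varphi_k$ at these primes are conjugate to
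\begin{equation}\label{local}
(\sigma_v, \Fr_v) \mapsto (\partial_{>k}\hat{w}_v, \, 1), \qquad (\sigma_{\fq_i}, \Fr_{\fq_i}) \mapsto (\hat{g}_i, \, h m_i \, \partial_{>k}\tilde{f}_i).
\end{equation}
These formulas respect the tame relations. Indeed, ${\rm N}v \equiv 1 \bmod |N|$, and both $m_i$ and $\partial_{>k}\tilde{f}_i$ commute with $\hat{g}_i$. For $\varphi_0$, we take the map $G_K \to \Delta$.

Suppose that $\varphi_{k-1}$ has been constructed. We have $Q_k = M \rtimes Q_{k-1}$ with $M := M_k \cap Q_k$. By Lemma \ref{cubelem} (2), $M$ is an $\bF_p[Q_{k-1}]$-module generated by $\hat{g}_k$. At each prime of $\Sigma \cup \{\fq_1, \ldots, \fq_{k-1}\}$, a conjugate of \eqref{local} lifts the restriction of $\varphi_{k-1}$, and thus defines a local cohomology class with values in $M$. Apply Lemma \ref{oneprime} to these classes, with $g = \hat{g}_k$ and $\gamma = h \, \partial_{>k}\tilde{f}_k \in Q_{k-1}$. We obtain a prime $\fq_k$ and a cocycle $z$. Put $\varphi_k(\sigma) := z(\sigma)\varphi_{k-1}(\sigma)$.

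Then $\varphi_k(\sigma_{\fq_k}) = \hat{g}_k$, so $\varphi_k$ is surjective. Moreover, $\varphi_k(\Fr_{\fq_k}) \in M\gamma$. Since $\gamma$ acts on $M = M^H \oplus (h-1)M$ as $h$ does, conjugation by a suitable element of $M$ moves this element into $M^H\gamma$, and it fixes $\hat{g}_k$. This defines $m_k$ and completes the induction.

Let $\varphi$ be the last of these maps. Since it is surjective, we can remove the conjugations by changing the places.
\end{proof}

Note that each $\fq_i$ is inert in $K'$. We lift $H \subseteq Q$ to a subgroup of $\cG_T$, so that $\cG_T = P_T \rtimes H$.

\begin{proposition}\label{present}
There are a pro-$p$ group $\Phi$ with an action of $H$, an $H$-equivariant surjection $\Phi \to P_T$ inducing $\Phi^{\el} \simeq P_T^{\el}$, elements $t_i, w_v, f_v \in \Phi$ and $f_i \in \Phi^H$ $(i \in \cP, \ v \in \Sigma)$, and homomorphisms $\pi_x \colon \Phi \rtimes H \to E$ $(x \subseteq \cP)$ with the following properties.
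\begin{itemize}
\item[(1)] The elements $t_i$ and $w_v$ map to generators of inertia at $\fq_i$ and $v$. The kernel of $\Phi \rtimes H \to \cG_T$ is normally generated by the elements
\[
f_v w_v f_v^{-1} w_v^{-{\rm N}v} \quad (v \in \Sigma), \qquad r_i := f_i t_i f_i^{-1} t_i^{-({\rm N}\fq_i)^{p-1}} \quad (i \in \cP).
\]
\item[(2)] The map $\pi_x$ is the identity on $H$, and its image contains $\Delta$. We have $\pi_x(t_i) = g_{s(i)}$ if $i \in x$, and $\pi_x(t_i)=1$ otherwise.
\item[(3)] For $w \in \Phi$, the map $u(w) \colon x \mapsto \pi_x(w)$ belongs to $\cC$. In $\overline{\cC}$, we have $u(w_v) = \hat{w}_v$ and $\partial_i u(f_i) = \hat{f}_i$.
\end{itemize}
\end{proposition}
\begin{proof}
The prime-to-$p$ part of $\Fr_{\fq_i} \in \cG_T$ maps to $h \in Q$. By the Schur--Zassenhaus theorem, we may assume that it equals $h \in \cG_T$, after moving the place above $\fq_i$ by an element of $\ker(\varphi)$. Then $H$ acts on $\langle \sigma_{\fq_i} \rangle$ by the Teichm\"uller character. The element $\Fr_{\fq_i}^{p-1}$ is a Frobenius element over $K'$. It lies in $P_T^H$, and its image under $\varphi$ is $m_i^{-1}\hat{f}_i$.

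The kernel of $P_T \to P_\Sigma$ is normally generated by the $\sigma_{\fq_i}$, and $\varphi$ maps it onto $\ker(Q \to \Delta)$. Hence $\varphi^{-1}(Y)$ surjects onto $P_\Sigma$. Let $P^0$ be a minimal $H$-stable subgroup of $\varphi^{-1}(Y)$ which surjects onto $P_\Sigma$. By Maschke's theorem, we have $(P^0)^{\el} \simeq P_\Sigma^{\el}$.

Let $\Phi$ be the free pro-$p$ product of $P^0$ and groups $\langle t_i \rangle \simeq \bZ_p$, on which $H$ acts by the Teichm\"uller character. Sending $t_i$ to $\sigma_{\fq_i}$, we get a surjection $\Phi \to P_T$. By Theorem \ref{koch} (1) and $\cU_\Sigma=0$, we have $\dim P_T^{\el} = \dim P_\Sigma^{\el} + |\cP|$, and so $\Phi^{\el} \simeq P_T^{\el}$. Let $w_v$ and $f_v$ be lifts of $\sigma_v$ and $\Fr_v$. Let $f_i \in \Phi^H$ be a lift of $\Fr_{\fq_i}^{p-1}$, which exists because $p \nmid |H|$.

Let $R := \ker(\Phi \to P_T)$. If (1) fails, there is a non-zero $\Phi$-invariant homomorphism $\chi \colon R \to \bF_p$ which kills the listed elements and their $H$-conjugates. Then $\Phi/\ker(\chi)$ is a central extension of $P_T$ by $\bF_p$. It is not split, because $R$ lies in the Frattini subgroup of $\Phi$. On the other hand, the map $G_{K'_\fl} \to P_T$ lifts to it for every $\fl \mid T$, because the tame relation at $\fl$ holds in it. This contradicts Theorem \ref{koch} (2).

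Define $\pi_x$ to be $\varphi \colon P^0 \rtimes H \to \Delta$ on $P^0 \rtimes H$, and by the formula in (2) on the $t_i$. Then $u$ is a homomorphism $\Phi \rtimes H \to \cC$ which lifts $\varphi$, as one checks on generators. This gives (3).
\end{proof}

\subsection{Choice of a Point of the Grid}

\begin{proposition}\label{select}
If $\eta$ is small enough, then there is a point $x \in X_S$ such that
\begin{itemize}
\item[(1)] $\pi_x(w_v) = n_v$ for all $v \in \Sigma$,
\item[(2)] $\pi_x(f_{x_s})$ lies in $N$ and has image $\omega_{d_s}$ in $W$, for all $s \in S$.
\end{itemize}
\end{proposition}
\begin{proof}
By Proposition \ref{present}, the values and the components of $u(w_v)$ lie in $N$, and those of $u(f_i)$ lie in $N^H$. Using a bar for images in $W$, we define
\[
\Theta(x) := \left( \big( n_v^{-1}\pi_x(w_v) \big)_{v}, \ \big( \omega_{d_s}^{-1} \, \overline{\pi_x(f_{x_s})} \big)_{s} \right) \in G := \prod_{v \in \Sigma} N \times \prod_{s \in S} W^H.
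\]
The proportion of points $x \in X_S$ with $\Theta(x)=1$ is
\begin{equation}\label{count}
\frac{1}{|G|} \sum_{\xi} \dim(\xi) \, \bE_x \, {\rm tr}\, \xi(\Theta(x)),
\end{equation}
where $\xi = \bigotimes_v \xi_v \otimes \bigotimes_s \xi_s$ runs through the irreducible unitary representations of $G$. The $\xi_s$ are characters, by Lemma \ref{span} (2).

By \eqref{linear}, we have $n_v^{-1}\pi_x(w_v) \in N_2$. Hence, if all the $\xi_s$ are trivial and all the $\xi_v$ are trivial on $N_2$, then $\xi(\Theta(x))=1$. These $\xi$ contribute at least $1/|G|$ to \eqref{count}. It therefore suffices to show that $\bE_x \, {\rm tr}\, \xi(\Theta(x)) = O(\eta)$ for every other $\xi$, with a constant depending only on $N$, $W$, $S$, and $\Sigma$.

For such a $\xi$, let $j \geq 2$ be the largest integer such that some $\xi_v$ is non-trivial on $N_j$, or some $\xi_s$ is non-trivial on $W_{j-1}^H$. By Schur's lemma, $N_j$ acts in $\xi_v$ through a character $\psi_v$ of $N_j/N_{j+1}$. Let $J \subseteq S$ have $j$ elements. We say that a function on $X_S$ is of lower order if it is independent of $x_k$ for some $k \in J$. We expand
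\[
\pi_x(w_v) = \prod_{I \subseteq S} u(w_v)_{x_I}, \qquad \pi_x(f_{x_s}) = \prod_{I \subseteq S} u(f_{x_s})_{x_I}.
\]
In the first product, the factors with $I \supsetneq J$ are killed by $\xi_v$, and those with $I \not\supseteq J$ are of lower order. In the second, the factors with $|I| \geq j$ are killed by $\xi_s$, and those with $I \cup \{s\} \not\supseteq J$ are of lower order. The only remaining factors are those with $I=J$ in the first product, and those with $s \in J$ and $I = J \setminus \{s\}$ in the second. They contribute the scalar
\[
\vartheta(x_J) := \prod_{v \in \Sigma} \psi_v\big( u(w_v)_{x_J} \big) \prod_{s \in J} \xi_s \Big( \overline{u(f_{x_s})_{x_{J \setminus \{s\}}}} \Big).
\]
Writing the traces in terms of matrix entries, we see that ${\rm tr}\, \xi(\Theta(x))$ is a sum of boundedly many terms $\vartheta(x_J) \prod_{k \in J} F_k(x)$, where $|F_k| \leq 1$ and $F_k$ is independent of $x_k$. We fix the coordinates outside $J$. It remains to choose $J$ so that $\vartheta$ is a non-trivial character of an $\eta$-uniform map. For this we use Proposition \ref{present} (3), Lemma \ref{cubelem} (1), and Definition \ref{model}.

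Suppose first that some $\psi_v$ is non-trivial. By Lemma \ref{span} (1), it is non-trivial on $\Gamma_J$ for some face $J$ with $j$ elements. For $s \in J$, the set $J \setminus \{s\}$ is a face and $J \notin \cA$, so $u(f_{x_s})_{x_{J \setminus \{s\}}}$ lies in $N_j$ and is killed by $\xi_s$. Thus $\vartheta(x_J) = \prod_v \psi_v(\alpha_J(x_J)_v)$, as desired.

Suppose next that all the $\psi_v$ are trivial. Then some $\xi_s$ induces a non-trivial character of $W_{j-1}^H/W_j^H$. By Lemma \ref{span} (3), it is non-trivial on $\Gamma^H_{J \setminus \{s\}}$ for some $J \in \cA$ with $s \in J$ and $|J|=j$. All the sets $J \setminus \{k\}$ with $k \in J$ are faces. Thus $\vartheta(x_J) = \prod_{k \in J} \xi_k(\beta_J(x_J)_k)$. This completes the proof.
\end{proof}

\section{Class Groups in Fixed Degree}

\begin{theorem}\label{relative}
Suppose that $K'/K$ satisfies Hypothesis \ref{hyp}. Let $e \geq 1$, and let $A$ be a finite abelian group which is killed by $p^e$ and has rank at least $40pe$. Then there are infinitely many totally real extensions $F/K$ of degree $p$ such that $A_F \simeq A$ and $FK'/K$ is Galois with group $\Aff$.
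\end{theorem}
\begin{proof}
Let $x$ be as in Proposition \ref{select}. We form three successive quotients
\[
\Phi \rtimes H \to \Psi \to \Psi' \to \cG.
\]
For $\Psi$, we kill $t_i$ for $i \notin x$, $t_i^p$ for $i \in x$, and $w_v$ for $v \in \Sigma \setminus \{v_1, \ldots, v_\rho\}$. For $\Psi'$, we also kill $w_{v_1}, \ldots, w_{v_\rho}$. For $\cG$, we also kill $r_i$ for $i \in x$. By Proposition \ref{present} (1), we have $\cG = \Gal(\Omega/K)$. Here $\Omega$ is the maximal pro-$p$ extension of $K'$ which is unramified outside the $\fq_i$ with $i \in x$, and whose ramification indices divide $p$.

By Proposition \ref{select}, the map $\pi_x$ induces compatible homomorphisms
\[
\Psi \to (C \oplus Y) \wr \Aff, \qquad \Psi' \to C \wr \Aff, \qquad \cG \to \Aff,
\]
the last of which is surjective. Let $\Psi_0$, $\Psi'_0$, and $\cG_0$ be the inverse images of $H \subseteq \Aff$, and let $F$ be the fixed field of $\cG_0$. It is totally real of degree $p$ over $K$, and $\Gal(FK'/K) = \Aff$. We compute $A_F$ in four steps.

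\emph{Step 1: $A_F$ is the maximal abelian pro-$p$ quotient of $\cG_0$.} Each inertia group in $\cG$ either has order prime to $p$, or maps isomorphically onto $V$ and thus meets $\cG_0$ trivially. Hence every abelian $p$-extension of $F$ in $\Omega$ is unramified. Conversely, the Galois closure over $K$ of the Hilbert $p$-class field of $F$ is an unramified $p$-extension of $FK'$, so it lies in $\Omega$.

\emph{Step 2: $\varepsilon$ is not a $p$-th power at $\fq_i$.} Evaluation at $\{i\}$ gives a homomorphism $Q \to E/N_2 \to \Aff$. Composing it with $\varphi$, we get an $H$-equivariant character $\chi \colon P_T \to V$. Since $\lambda_{s(i)} \neq 0$, it is ramified exactly at $\fq_i$ and at the primes above $v_0$. The reciprocity law says that $\sum_\fl \chi_\fl(\varepsilon)=0$, and only the ramified primes contribute. As $H$ acts on $V$ and on $\langle \varepsilon \rangle$ by the same character, the $p-1$ primes above $v_0$ give equal contributions. These are non-zero by Lemma \ref{sigma} (2). Hence $\chi_{\fq_i}(\varepsilon) \neq 0$.

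\emph{Step 3: $\dim H^1(\Psi_0, \bF_p) \leq r + \rho$.} Write $\Psi = \Psi_p \rtimes H$. Since $\Phi^{\el} \simeq P_T^{\el}$, we have $\Psi_p^{\el} \simeq P_{T'}^{\el}$ for $T' := \{\fq_i \mid i \in x\} \cup \{v_1, \ldots, v_\rho\}$. By Theorem \ref{koch} (1), Lemma \ref{sigma} (3), and Step 2, this is an extension of $Y$ by a proper quotient of $\bigoplus_{i \in x} \bF_{\fl_i}^\times/p$, where $\fl_i$ is the prime of $K'$ above $\fq_i$. The element $h$ acts on $\bF_{\fl_i}^\times/p$ by ${\rm N}\fq_i \equiv h$. Therefore
\[
\dim \Psi_p^{\el} \leq \rho + r + 1, \qquad H^1(\Psi, \bF_p)=0.
\]
Let $I_V \subseteq \bF_p^V$ be the submodule of maps whose values have sum zero. It consists of the polynomial maps of degree at most $p-2$. Hence its composition factors are the characters of $H$, each occurring once, and $\dim H^1(\Psi, I_V) \leq \dim \Psi_p^{\el}$. The constant maps lie in $I_V$, so the sequence $0 \to I_V \to \bF_p^V \to \bF_p \to 0$ gives an exact sequence
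\[
0 \to \bF_p \to H^1(\Psi, I_V) \to H^1(\Psi, \bF_p^V) \to 0.
\]
The bound now follows from Shapiro's lemma.

\emph{Step 4: the computation of $\cG_0^{\ab}/p^{e+1}$.} Evaluation at $0 \in V$ is a homomorphism $(C \oplus Y)^V \rtimes H \to C \oplus Y$, and it induces ${\rm ev} \colon \Psi_0 \to C \oplus Y$. Suppose that $w \in \Psi$ maps to an element $b \in (C \oplus Y)^V$. Then the normal closure of $w$ in $\Psi$ lies in $\Psi_0$, and ${\rm ev}$ maps it onto the subgroup generated by the values of $b$.

Taking $b = (1-\tau)\delta_{a_s}$ and $b=b_y$, we see that ${\rm ev}$ is surjective. By Step 3, it induces an isomorphism $\Psi_0^{\ab}/p \simeq C/pC \oplus Y$. The values of the elements $n_{v_l} = (1-\tau)b_{y_l}$ generate $Y$. Hence $(\Psi'_0)^{\ab}/p \simeq C/pC$. Thus $(\Psi'_0)^{\ab}/p^{e+1}$ is generated by $r$ elements and surjects onto $C = (\bZ/p^{e+1})^r$, so that
\[
{\rm ev} \colon (\Psi'_0)^{\ab}/p^{e+1} \simeq C.
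\]
By Proposition \ref{select} (2), the image of $r_{x_s}$ in $C \wr \Aff$ is
\[
[\omega_{d_s}, g_s] = (1-\tau)\omega_{d_s} = p(\tau-1)\delta_{d_s},
\]
whose values generate $\langle pd_s \rangle$. By Step 1 and \eqref{presA}, we conclude that $A_F/p^{e+1}A_F \simeq A$. Since $p^eA=0$, this implies $A_F \simeq A$.

The extension $F/K$ is ramified at the primes $\fq_i$ with $i \in x$, and these can be chosen outside any finite set. Hence we obtain infinitely many fields.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{main}
For every odd prime $p$, there is a power $D_p$ of $p$ with the following property. If $A$ is a finite abelian group of exponent $p^e>1$ and rank at least $40pe$, then $A_F \simeq A$ for infinitely many totally real fields $F$ of degree $D_p$.
\end{theorem}
\begin{proof}
Take a prime $\ell \equiv 1 \bmod 2(p-1)$, and let $k$ be the subfield of $\bQ(\mu_\ell)$ of degree $p-1$. It is real. Let $\bQ_n$ be the $n$-th layer of the cyclotomic $\bZ_p$-extension of $\bQ$. Its class number is prime to $p$ by \cite[Theorem 10.4]{Wa}. The $\mu$-invariant of the cyclotomic $\bZ_p$-extension of the abelian field $k$ vanishes by \cite{FW}. Hence the rank of $A_{k\bQ_n}$ is bounded independently of $n$ (See \cite[Proposition 13.23]{Wa}). Thus $k\bQ_n/\bQ_n$ satisfies Hypothesis \ref{hyp} for some $n$ depending only on $p$. By Theorem \ref{relative}, we can take $D_p = p^{n+1}$.
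\end{proof}

\begin{corollary}\label{ranks}
Let $A'$ be any finite abelian $p$-group.
\begin{itemize}
\item[(1)] There are infinitely many totally real fields $F$ of degree $D_p$ with $pA_F \simeq A'$.
\item[(2)] There are infinitely many totally real fields of degree $D_p$ whose class groups have $A'$ as a direct summand.
\end{itemize}
\end{corollary}
\begin{proof}
Choose a finite abelian $p$-group $A''$ with $pA'' \simeq A'$. Apply Theorem \ref{main} to $A'' \oplus (\bZ/p)^n$ and to $A' \oplus (\bZ/p)^n$ for large $n$.
\end{proof}

\begin{example}\label{small}
If the class number of the field $k$ in the proof of Theorem \ref{main} is prime to $p$, then $k/\bQ$ satisfies Hypothesis \ref{hyp} with $\rho=0$, and we can take $D_p=p$. For every prime $\ell \leq 151$, the maximal real subfield of $\bQ(\mu_\ell)$ has class number one by \cite{Mi}. So do its subfields, since $\ell$ is totally ramified. The following table therefore shows that we can take $D_p=p$ for all odd $p \leq 37$.
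\[
\begin{array}{c|ccccccccccc}
p & 3 & 5 & 7 & 11 & 13 & 17 & 19 & 23 & 29 & 31 & 37 \\ \hline
\ell & 5 & 17 & 13 & 41 & 73 & 97 & 37 & 89 & 113 & 61 & 73
\end{array}
\]
\end{example}

\begin{example}
Suppose that $p=3$, and let $k$ be any real quadratic field whose class number is prime to $3$. By Theorem \ref{relative}, every finite abelian group of exponent $3^e>1$ and rank at least $120e$ is the $3$-class group of infinitely many totally real cubic fields with quadratic resolvent $k$.
\end{example}

\end{document}
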